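# On Approximating the Smallest Run-Length Grammar within $O(\log\log n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lempel-Ziv and Lyndon factorizations give lower bounds on the size of the smallest grammar of a string. Both can be too small by a logarithmic factor, and the classical approximation algorithms lose this factor. We give a randomized polynomial-time algorithm that approximates the smallest run-length grammar of any string of length $n$ within $O(\log\log n)$. For ordinary grammars we obtain the same ratio on strings whose powers have bounded exponent, and the ratio $O((\log\log n)^2+\log E)$ on strings whose powers have exponent at most $E$.

## 1 Introduction

A *straight-line program* (SLP) builds a string from its letters by rules $X=YZ$. A *run-length grammar* [9] may also use rules $X=Y^k$. Both are standard representations of repetitive data and underlie many compressed indexes. The smallest grammar problem asks for a grammar of minimum size for a given string.

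Rytter [10] and Charikar et al. [3] approximated the smallest SLP within $O(\log(n/g))$, where $n$ is the length of the string and $g$ is the optimum. The same ratio for run-length grammars follows from Kociumaka, Navarro and Prezza [7]. These are the best published polynomial-time ratios that we know.

Two obstacles stand in the way of an improvement. The first is a lack of lower bounds. The analyses in [3, 10] compare the output with the size $z$ of the non-overlapping Lempel-Ziv factorization. The optimum can exceed $z$ by a factor of $\Omega(\log n)$ for SLPs [2], and of $\Omega(\log n/\log\log n)$ for run-length grammars [1]. The size $m$ of the Lyndon factorization is another lower bound for SLPs [4]. However, Kärkkäinen, Kempa, Nakashima, Puglisi and Shur [6] proved that $m<2z$, so it cannot help.

The second obstacle is arithmetic. An SLP for $a^{k_1}ba^{k_2}b\cdots$ is essentially an addition chain for the numbers $k_i$. A ratio of $o(\log n/\log\log n)$ for SLPs would therefore improve on Yao's method for addition chains [3, 11]. This obstacle depends on high powers, and it disappears when rules $X=Y^k$ are allowed.

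This leads to our question: *once powers are set aside, is a nearly logarithmic loss still necessary?* We show that the loss can be reduced exponentially. Our main result (Theorem 2) is an $O(\log\log n)$-approximation of the smallest run-length grammar, for all strings over all alphabets. In Section 4 we derive the bounds for SLPs stated in the abstract. By the separations above, these ratios cannot be certified by $z$ or $m$. Our analysis works directly with an unknown optimal grammar.

We use two earlier tools. One is the grammar construction of [7]. The other is the restricted form [7, 8] of Jeż's recompression [5], whose required properties we prove in Lemma 4.

## 2 Basic Notions

Logarithms are binary, and all constants in $O(\cdot)$ are absolute. An integer $\pi\ge1$ is a *period* of $w$ if $w[i]=w[i+\pi]$ whenever both letters exist. By the Fine–Wilf theorem, a string with periods $\pi,\pi'$ and length at least $\pi+\pi'$ has period $\gcd(\pi,\pi')$. A *run* is a word $a^e$, where $a$ is a letter and $e\ge1$. The *run-length encoding* of a word replaces each maximal run $a^e$ by a single letter $(a,e)$.

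We identify nonterminals with the strings they generate. Thus a *run-length grammar* for $T$ is a finite set of nonempty strings, called *symbols*, that contains $T$. Each symbol $X$ other than a letter has a *rule* $X=YZ$ or $X=Y^k$, where $Y,Z$ are symbols and $k\ge2$. The *size* is the number of rules. An SLP uses only rules of the first kind. Allowing longer right-hand sides and counting their total length changes the optimum by a constant factor.

Let $d_k(U)$ be the number of distinct substrings of $U$ of length $k$, and let $\delta(U)=\max_k d_k(U)/k$.

**Theorem 1** ([7]). *Given a string $U$ with $\delta=\delta(U)$, a run-length grammar for $U$ of size $O(\delta\log(2|U|/\delta))$ can be constructed in expected polynomial time.*

*Positions* are the gaps between letters, so in a string $S$ the interval $[a,b]$ *spells* $S[a+1..b]$. We write $[x\pm r]$ for $[x-r,x+r]$. The string spelled by this interval is the *window* $\langle x,r\rangle$. Two intervals *touch* if they share a point.

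## 3 Proof of the Upper Bound

This section proves the following result.

**Theorem 2.** *There is a randomized algorithm that, given a string $T$ of length $n\ge2$, runs in expected polynomial time and always returns a run-length grammar for $T$. The expected size of this grammar is $O(g\log\log(4n/g))$, where $g$ is the size of the smallest run-length grammar for $T$.*

Fix $T$ and put $H=\lceil\log(4n/g)\rceil$. The algorithm tries all $O(\log n)$ candidates for $H$ and keeps the smallest output. Extend $T$ in both directions by infinitely many copies of a new letter $\#$. Call the result $S$, with $T$ occupying $[0,n]$. For the analysis only, fix a smallest run-length grammar $G$ for $\#^NT\#^N$, where $N=2^{H+8}$. It has at most $g+3$ rules.

The plan is as follows. We greedily collect $O(g)$ windows of $S$, counted over all length scales together. At each scale, the places not explained by these windows are then isolated. This lets us reduce $T$ to $O(g)$ strings, each described in terms of shorter ones by about $H$ runs. We prove that the concatenation $U$ of the descriptions has $\delta(U)=O(g)$ in expectation. Applied to $U$, Theorem 1 loses only a factor of $O(\log H)$.

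We begin with two auxiliary facts. The first is a version of the standard observation that every substring crosses the boundary of a rule (see [3]).

**Lemma 3.** *Let $w$ be a substring of $S$ with $2\le|w|\le N$. There are an occurrence $[a,b]$ of $w$, a position $q\in[a-|w|,b]$, and symbols $Y,Z$ of $G$ such that an occurrence of $Y$ ending at $q$ and an occurrence of $Z$ starting at $q$ together cover $[a,b]$.*

*Proof.* Take an occurrence in $S$ of a shortest symbol $X$ containing $w$. If $X=YZ$, then $w$ crosses the boundary between $Y$ and $Z$. If $X=V^k$ and $w$ lies in two consecutive copies of $V$, take $Y=Z=V$. Otherwise $|V|<|w|$, and $w$ has an occurrence starting in the first copy of $V$. In this case take $Z=X$, and let $Y$ be the letter preceding $X$. ∎

The second fact provides nested partitions of $S$ that treat equal substrings alike.

**Lemma 4.** *There are random sets $B_t\subseteq C_t\subseteq\mathbb Z$ for $t\ge0$, both decreasing in $t$, with $B_0=\mathbb Z$ and $0,n\in B_t$, that have the following properties. Call an interval between consecutive elements of $C_t$ a $t$-block.*

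1. *Every $t$-block has length at most $2^t$. In each outcome, membership of $x$ in $B_t$ and in $C_t$ depends only on $\langle x,2^t\rangle$.*
2. *The two $t$-blocks meeting at a position of $C_t\setminus B_t$ spell the same string. If $t'>t$, every $t'$-block is a $t$-block or has both ends in $B_t$.*
3. *For a fixed interval $I$ of length at most $k2^t$, where $k\ge1$, we have $\mathbb E\,|B_t\cap I|^2=O(k^2)$.*
4. *If $s\le t$ and $\langle x,2^t\rangle$ has a period at most $2^s$, then $\Pr[x\in B_t]=O(4^{s-t})\Pr[x\in B_s]$.*

*The sets for $t\le H$ can be sampled in polynomial time.*

*Proof.* We maintain a partition of $S$ into named *segments*, whose ends are called *cuts*. Initially every letter is a segment named by that letter. In round $i=0,1,\ldots$, a segment is *short* if its length is at most $\tau_i=2^{i/8}$. The round has two steps.

- *Run step.* Merge every maximal sequence of two or more short segments with the same name.
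- *Pair step.* Color the names left or right, uniformly and independently. Merge every short left segment with the next segment if that one is short and right.

A new segment is named by the round, the step and the names of its parts. The two infinite runs of $\#$ become segments in the first step and never change. Hence $0$ and $n$ remain cuts, and only $T$ needs to be processed. Let $A_i$ be the set of cuts before round $i$.

For $t\le6$ put $B_t=C_t=\mathbb Z$. For $t>6$ put $B_t=A_{8(t-6)}$. Obtain $C_t$ from $B_t$ by restoring every cut deleted in a run step that formed a segment longer than $2^{t-1}$. Such a segment is still present in $B_t$. Conversely, every segment of $B_t$ longer than $2^{t-1}$ was formed in a run step. This gives $C_{t+1}\subseteq C_t$, the length bound in (1), and the first claim of (2).

A $t'$-block is a segment of $B_{t'}$ or one of the equal parts of a long segment. If that long segment was already present in $B_t$, the part is a $t$-block. In all other cases the ends of the block lie in $B_t$. This proves (2).

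The decision at $x$ in a step of round $i$ depends only on the letters and the history of cuts within distance $\tau_i$. So the history of $x$ before round $i$ is determined by the letters within distance $2\sum_{j<i}\tau_j<23\tau_i$. To decide whether $x\in C_t$, it suffices to know the histories within distance $2^{t-1}$. Since $2^{t-1}+23\cdot2^{t-6}\le2^t$, we get (1).

For (3), let $M_i=|A_i\cap I|$. After the run step of round $i$, at most $a_i=2|I|/\tau_i+4$ cuts in $I$ are adjacent to a segment that is not short. Every other cut separates short segments with different names, so the pair step deletes it with probability $1/4$. As $M_{i+1}\le M_i$,

$$\mathbb E M_{i+1}^2\le\mathbb E\left[M_i\left(\tfrac34M_i+\tfrac14a_i\right)\right]\le\tfrac45\,\mathbb EM_i^2+\tfrac5{16}a_i^2 .$$

We have $M_0\le a_0$, $a_i\le2^{1/8}a_{i+1}$ and $\frac45\cdot2^{1/4}<1$. Hence $\mathbb EM_i^2=O(a_i^2)$, which gives (3).

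For (4), let $\pi\le2^s$ be the period and let $8s\le i<8(t-6)$. Suppose $x$ is a cut after the run step of round $i$. Then so are $x-\pi$ and $x+\pi$, because $24\tau_i+\pi\le2^t$. Both segments at $x$ are therefore short, and $x$ survives the round with probability at most $3/4$. Now use $(3/4)^8<1/4$ and $A_{8s}\subseteq B_s$. If $t\le s+6$, the claim follows from $B_t\subseteq B_s$. ∎

An interval *has level at least $j$* if it is a $t$-block for some $t\ge j$. We regard a sequence of blocks as a word whose letters are the strings that the blocks spell. Properties 2 and 3 give the following.

**Corollary 5.** *If two adjacent blocks of level at least $j$ spell different strings, their common end lies in $B_j$. Hence consecutive blocks of level at least $j$ that all touch a fixed interval of length $O(2^j)$ form $O(1)$ runs in expectation, however the blocks are selected.*

### 3.1 Border Sites

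We first show that few essentially different windows occur near the ends of the symbols of $G$. The count is over all scales together.

**Definition 6.** A *site* is a pair $(t,x)$ with $1\le t\le H$ and $x\in\mathbb Z$. Its *level* is $t$. For an integer $\rho\ge1$, it is a *$\rho$-border site* if:

- $\langle x,(\rho+2)2^t\rangle$ occurs within the first or the last $2^{t+11}$ letters of a symbol of $G$, and
- $\langle x,\rho2^t\rangle$ has no period at most $2^t/16$.

**Lemma 7.** *For each $\rho$, the $\rho$-border sites can be divided into $O(g)$ classes, each consisting of sites of one level, with the following property. If $(t,x)$ and $(t,x')$ are in the same class, then $\langle x,\rho2^t\rangle=\langle x'+d,\rho2^t\rangle$ for some $d$ with $|d|\le2^t$.*

*Proof.* By symmetry it suffices to treat windows near right ends. Fix $t$, and put $\ell=2^t$ and $\Lambda=2^{11}\ell$. Arrange the symbols of $G$ in a weighted forest:

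- If $X=YZ$ and $|Z|\ge\Lambda$, link $X$ to $Z$ with weight $0$.
- If $X=YZ$ and $|Z|<\Lambda$, link $X$ to $Y$ with weight $|Z|$.
- If $X=Y^k$ and $|Y|\ge\Lambda$, link $X$ to $Y$ with weight $0$.

All other symbols are roots. Let $h(X)$ be the total weight from $X$ to its root.

Choose a residue $\varphi$ modulo $\ell$. Mark a symbol $X$ linked to $X'$ if $(h(X'),h(X)]$ contains an integer congruent to $\varphi$. By averaging, some $\varphi$ produces at most $\sum\min(1,\text{weight}/\ell)$ marks, where the sum is over all links. Also mark every root $X=Y^k$ with $|Y|>\ell/16$.

Summed over all $t$, a rule $X=YZ$ contributes at most

$$\sum_{t:\ 2^{t+11}>|Z|}\min(1,|Z|/2^t)=O(1).$$

A symbol $X=Y^k$ is marked only if $2^{t-4}<|Y|<2^{t+11}$. So there are $O(g)$ marks in total.

Now let $(t,x)$ be a $\rho$-border site, and let $u$ be a suffix of a symbol such that $|u|\le\Lambda$ and $u$ contains $\langle x,(\rho+2)\ell\rangle$. Follow the links from this symbol to the first symbol $X$ that is marked or is a root. The links passed have total weight less than $\ell$. Removing that many letters from the end of $u$ leaves a suffix of $X$, which still contains $\langle x,(\rho+1)\ell\rangle$.

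Thus $X$ is not a letter. Nor is it an unmarked root $Y^k$, since the window would then have period $|Y|\le\ell/16$. Hence $X$ is marked.

Let $o\le\Lambda$ be the distance from the center of this window to the right end of $X$. Classify the site by $(t,X,\lfloor o/\ell\rfloor)$. There are $O(g)$ classes. The windows of two sites in one class occur in $X$ with centers less than $\ell$ apart, which gives the required equality. ∎

### 3.2 Cores

The algorithm does not know the border sites. It collects enough of them by a rule similar to the maximal matching approximation of vertex cover.

**Definition 8.** Let $F$ be a set of sites. For $(t,x)\in F$, the interval $[x\pm3\cdot2^t]$ is a *core* of level $t$. A site $(t,x)$ is *regular* if $\langle x,2\cdot2^t\rangle$ occurs in a core of level $t$ or has a period at most $2^t/16$. Otherwise it is *singular*. A *conflict* is a pair of singular sites $(t,x)$, $(t',y)$ with $t'\in\{t-1,t\}$ and

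$$8\cdot2^t<|x-y|\le128\cdot2^t.$$

Start with $F=\{(H,i2^H):0\le i\le n/2^H\}$. While a conflict exists, add both of its sites to $F$. Every conflict has a copy within distance $O(n)$ of $[0,n]$, so we search only there.

**Lemma 9.** *The procedure stops with $|F|=O(g)$.*

*Proof.* The initial set has size $O(g)$. Given a conflict, let $w$ be spelled by the shortest interval containing $[x\pm4\cdot2^t]$ and $[y\pm4\cdot2^t]$. Then $|w|\le136\cdot2^t$.

Apply Lemma 3 to $w$. The two windows are disjoint, so in the resulting occurrence one of them avoids $q$. That window lies inside $Y$ or $Z$, within distance $2|w|\le2^{t'+11}$ of $q$. Its site is singular, and is therefore a $2$-border site.

No site of its class was already in $F$, since Lemma 7 would then make it regular. Thus every iteration adds a site from a new class. ∎

From now on $F$ is the final set, so there are no conflicts. Note that $F$ involves no random choices.

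The *pieces* of a core of level $t$ are the strings spelled by the $t$-blocks inside it, and by the intervals inside it with both ends in $B_t$.

**Lemma 10.** *If $v$ is a $t$-block with left end $x$ and $(t,x)$ is regular, then $v$ spells a piece of a core of level at most $t$.*

*Proof.* If $\langle x,2\cdot2^t\rangle$ occurs in a core of level $t$, the copy of $v$ there is a $t$-block by Lemma 4(1).

Otherwise this window has shortest period $\pi\le2^t/16$. Then $x+\pi\in C_t$ by Lemma 4(1), so $v$ has length at most $\pi$. Choose $s$ with $2\pi\le2^s<4\pi$. Then $s\ge1$ and $2^s<2^t/4$.

The sites $(s,x-4\cdot2^s)$ and $(s,x+5\cdot2^s)$ are not in conflict, so one of them, say $(s,y)$, is regular. Its window $\langle y,2\cdot2^s\rangle$ lies inside the periodic window and has length at least $8\pi$. By the Fine–Wilf theorem its shortest period is also $\pi$, which exceeds $2^s/16$. Hence it occurs in a core of level $s$.

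Shift $v$ by a multiple of $\pi$ into $[y\pm2^s]$, and then pass to the copy in that core. By Lemma 4(1), both moves preserve membership in $B_s$ and $C_s$ for all positions of $v$. By Lemma 4(2), $v$ is an $s$-block or has both ends in $B_s$. In either case it spells a piece. ∎

### 3.3 Zones

We next split the blocks near singular sites until only pieces and letters remain.

A singular site $(t,x)$ is a *leader* if there is no singular site $(t,y)$ with $x-8\cdot2^t\le y<x$. As there are no conflicts, distinct leaders of level $t$ are more than $128\cdot2^t$ apart. Moreover, every singular site $(t,y)$ is within $8\cdot2^t$ of a leader, namely the leftmost singular site of level $t$ in $[y-8\cdot2^t,y]$.

A *child* of a leader $(t,x)$ is a leader $(t-1,y)$ with $|x-y|\le128\cdot2^t$. The absence of conflicts forces $|x-y|\le8\cdot2^t$, so there is at most one child. Following children for as long as possible gives the *chain*

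$$(t,x_t),(t-1,x_{t-1}),\ldots,(f,x_f),\qquad x_t=x.$$

We call $p=x_f$ the *tip* of each leader in the chain. It satisfies $|x_s-p|<16\cdot2^s$.

Choose $\theta\in[0,1)$ uniformly, independently of the blocks, and put $r_t=(24+\theta)2^t$. The algorithm needs only the first $H$ bits of $\theta$.

**Definition 11.** Let $\operatorname{zone}_t(p)\subseteq[p\pm26\cdot2^t]$ be the union of the $t$-blocks at distance at most $r_t$ from $p$. A $t$-block is *active* if it lies in $\operatorname{zone}_t(p)$ for the tip $p$ of a leader of level $t$. In particular, $0$-blocks are inactive.

To *refine* a $t$-block, keep it if it is inactive. Otherwise divide it into $(t-1)$-blocks and refine those. The resulting blocks are called *tiles*. For a leader $(t,x)$ with tip $p$, let $\Omega(t,x)$ be the word obtained by refining the $t$-blocks of $\operatorname{zone}_t(p)$.

Every singular site of level $s$ is within $24\cdot2^s$ of the tip of a leader of level $s$. So for $s\ge1$, the left end of an inactive $s$-block is regular. By Lemma 10, refining a $t$-block produces only letters and pieces of cores of level at most $t$.

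**Lemma 12.** *Let $(t,x)$ be a leader whose chain ends at $(f,p)$.*

1. *When $\operatorname{zone}_t(p)$ is refined, an $s$-block is divided exactly if $s\ge f$ and it lies in $\operatorname{zone}_s(p)$.*
2. *The expected number of maximal runs in $\Omega(t,x)$ is $O(H)$.*
3. *If $\langle x',64\cdot2^t\rangle=\langle x,64\cdot2^t\rangle$, then $(t,x')$ is a leader and $\Omega(t,x')=\Omega(t,x)$.*

*Proof.* (1) Let $f\le s\le t$. Suppose that an $(s-1)$-block in $\operatorname{zone}_s(p)$ is active because of a leader $(s-1,y)$. Then $|y-x_s|\le42\cdot2^{s-1}+42\cdot2^s$, so this leader is the child of $(s,x_s)$. Thus $s>f$ and its tip is $p$. Conversely, if $s>f$, all $(s-1)$-blocks of $\operatorname{zone}_{s-1}(p)\subseteq\operatorname{zone}_s(p)$ are active. The claim follows by downward induction.

(2) Consider a position between two tiles that spell different strings. Let $s\ge f$ be least such that it lies in $\operatorname{zone}_s(p)$. Both tiles have level at least $s-1$, so the position belongs to $B_{s-1}\cap[p\pm26\cdot2^s]$. This set has expected size $O(1)$ for each $s$.

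(3) Whether $(s,y)$ is a leader depends only on $\langle y,10\cdot2^s\rangle$. The chain stays within $16\cdot2^t$ of $x$, and the child of $(s,x_s)$ need only be sought within $8\cdot2^s$ of $x_s$. So the given window determines the chain. It also determines all blocks in the zone, by Lemma 4(1). Now apply (1). ∎

We can now define the string to be compressed. In each core, of level $t$ say, choose one $t$-block for each distinct string spelled by its $t$-blocks. The *description* of a chosen block is the word obtained by dividing it into $(t-1)$-blocks and refining them. Let $U$ be the concatenation of the run-length encodings of all descriptions, each followed by its own new separator.

**Lemma 13.** *Given a run-length grammar $\Gamma$ for $U$, one can construct in polynomial time a run-length grammar for $T$ of size $O(|\Gamma|+\delta(U)+K)$, where $\mathbb EK=O(g)$.*

*Proof.* Create a symbol $a^e$ for each letter $(a,e)$ of $U$. This takes at most $d_1(U)\le\delta(U)$ rules. Each separator-free symbol of $\Gamma$ then stands for a substring of $S$, and we keep its rule.

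A symbol of $\Gamma$ that contains a separator occurs at most once in the derivation tree and is not a power. So the descriptions together are concatenations of at most $|\Gamma|+1$ separator-free symbols. With $O(|\Gamma|)$ further rules we obtain the strings of all chosen blocks.

Suppose a core of level $t$ contains $b$ positions of $B_t$. By Lemma 4(2), the string between two consecutive ones is a power of a chosen block. Hence $O(b^2)$ rules produce all other pieces of the core. By Lemmas 4(3) and 9, this costs $O(g)$ in expectation over all cores.

Descriptions at level $t$ use only letters and pieces of lower levels. By induction on $t$, all pieces are therefore generated.

Finally, every $H$-block of $T$ lies in one of the initial cores. Thus $T$ is a concatenation of fewer than $|B_H\cap[0,n]|$ powers of pieces. This number is $O(g)$ in expectation. ∎

### 3.4 Reference Words

It remains to bound $|U|$ and $\delta(U)$. For this we compare the refinement around a tip with a similar partition around the end of a symbol of $G$. The partition is a discrete analogue of the Whitney decomposition: its tiles grow with their distance from the center.

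**Definition 14.** A block is *$q$-admissible* if it is a single letter, or if for some $j\ge1$ it is a $j$-block at distance greater than $r_j$ from $q$. The maximal $q$-admissible blocks partition $S$. We denote this partition by $W(q)$ and again call its members tiles.

Any $j$-block touching a position farther than $26\cdot2^j$ from $q$ is $q$-admissible. Therefore

$$\text{a tile of }W(q)\text{ touching a position farther than }26\cdot2^j\text{ from }q\text{ has level at least }j.\tag{1}$$

The random offset $\theta$ makes $W(q)$ stable under small changes of $q$.

**Lemma 15.** *Let $q,q'$ be fixed positions with $|q-q'|\le2^s$, where $s\ge0$. The tiles of $W(q)$ that do not touch $[q\pm27\cdot2^s]$ are tiles of $W(q')$, with exceptions that are covered by $O(1)$ runs in expectation.*

*Proof.* Call a block *disputed* if it is admissible for exactly one of $q$ and $q'$. A tile of $W(q)$ that is contained in no disputed block is a tile of $W(q')$.

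Let $v$ be disputed, and let $j\ge1$ be least such that $v$ is a $j$-block. Then $r_j$ lies between the distances from $v$ to $q$ and to $q'$. If $j\le s$, this puts $v$ inside $[q\pm27\cdot2^s]$.

Suppose $j>s$, and put $b_j=|B_{j-1}\cap[q\pm27\cdot2^j]|$. The block $v$ lies inside $[q\pm27\cdot2^j]$ and has both ends in $B_{j-1}$. Its distance from $q$ exceeds $23\cdot2^j$, so by (1) the tiles inside it have level at least $j-1$. By Corollary 5, the tiles inside all disputed blocks with this $j$ form at most $b_j$ runs.

Condition on the partitions of Lemma 4. There are at most $b_j$ candidates for $v$, and each is disputed with probability at most $2^{s-j}$ over $\theta$. The expected number of exceptional runs is thus at most

$$\sum_{j>s}2^{s-j}\,\mathbb Eb_j^2=O(1).\qquad∎$$

**Definition 16.** Let $X$ be a symbol of $G$. If an occurrence of $X$ ends at $q$, let $\operatorname{suf}(X)$ be the word formed by the tiles of $W(q)$ inside $[q-\frac78|X|,q]$. Define $\operatorname{pre}(X)$ symmetrically at the start of $X$. These are the *reference words* of $X$.

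The choice of occurrence does not matter. Consider a $j$-block that touches $[q-\frac78|X|,q]$ and has distance greater than $r_j$ from $q$. Then $24\cdot2^j<\frac78|X|$, so the block, extended by $2^j$ on both sides, lies inside $X$. By Lemma 4(1) it is present in every occurrence of $X$.

A word is *assembled from* some other words if it is written as a concatenation of *parts*, each of which is a run or a substring of one of those words.

**Lemma 17.** *Each reference word can be assembled from reference words of shorter symbols with $O(1)$ parts in expectation.*

*Proof.* By symmetry we treat $\operatorname{suf}(X)$, which is empty if $X$ is a letter. Fix an occurrence of $X$ ending at $q$. The rule of $X$ is $X=YZ$ or $X=Z^k$. Choose $s$ with $|Z|\le2^s<2|Z|$.

The tiles inside $[q-\frac78|Z|,q]$ form $\operatorname{suf}(Z)$. The other tiles touching $[q-27\cdot2^s,q]$ have level at least $s-O(1)$ by (1). They form $O(1)$ runs in expectation by Corollary 5. It remains to treat the tiles farther left.

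*Case 1: $X=YZ$.* Apply Lemma 15 with $q'=q-|Z|$. Apart from an expected $O(1)$ runs, the remaining tiles belong to $W(q')$. They lie in $[q'-\frac78|Y|,q']$, so each stretch between exceptional runs is a substring of $\operatorname{suf}(Y)$.

*Case 2: $X=Z^k$.* Let $x$ separate two remaining tiles that spell different strings. Then $26\cdot2^j<q-x\le52\cdot2^j$ for some $j\ge s$, and $x\in B_j$ by (1) and Corollary 5. The window $\langle x,2^j\rangle$ lies inside $X$, so it has period $|Z|\le2^s$. By Lemma 4(3) and 4(4), the expected number of such $x$ is at most

$$\sum_{j\ge s}O(4^{s-j})\;\mathbb E\,\bigl|B_s\cap[q-52\cdot2^j,q]\bigr|=\sum_{j\ge s}O(2^{s-j})=O(1).\qquad∎$$

### 3.5 Proof of the Main Theorem

The next lemma is the key step. A chain first stays close to the end of a symbol of $G$. If it moves away, it reaches a border site, and there are few classes of those.

**Lemma 18.** *For every leader $(t,x)$, the word $\Omega(t,x)$ can be assembled, with $O(1)$ parts in expectation, from reference words and at most one word $\Omega(s,y)$. Here $s<t$, and $(s,y)$ is both a leader and a $64$-border site.*

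*Proof.* Apply Lemma 3 to $w=\langle x,128\cdot2^t\rangle$, obtaining $q$, $Y$ and $Z$. By Lemma 12(3) we may assume that the resulting occurrence of $w$ is centered at $x$. Then $|x-q|\le384\cdot2^t$. Let the chain of $(t,x)$ end at $(f,p)$. None of these objects depends on the random choices.

We have $\operatorname{zone}_t(p)\subseteq[x\pm42\cdot2^t]$. So every point of the zone is within $426\cdot2^t$ of $q$, and the symbol $Y$ or $Z$ on its side of $q$ extends at least $86\cdot2^t$ beyond it. Since $426/512<7/8$,

$$\operatorname{zone}_t(p)\subseteq\left[q-\tfrac78|Y|,\ q+\tfrac78|Z|\right].\tag{2}$$

Let $j$ be the least integer with $j\ge f$ and $|p-q|\le2^j$. As $|p-q|\le400\cdot2^t$, we have $j\le t+9$. Put $I=[p\pm27\cdot2^j]$ and $s=j-10<t$.

Consider first the tiles of $\Omega(t,x)$ that do not touch $I$. They lie outside $\operatorname{zone}_f(p)$, so they are tiles of $W(p)$ by Lemma 12(1). By Lemma 15 they are tiles of $W(q)$, apart from an expected $O(1)$ runs. No tile of $W(q)$ has $q$ in its interior. By (2), these tiles can therefore be assembled from $\operatorname{suf}(Y)$ and $\operatorname{pre}(Z)$ with $O(1)$ parts in expectation.

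Now consider the tiles that touch $I$.

*Case 1: $s<f$.* All tiles have level at least $f-1\ge j-10$. By Corollary 5, those touching $I$ form $O(1)$ runs in expectation.

*Case 2: $s\ge f$.* Let $(s,y)$ be the member of the chain at level $s$. The tiles in $\operatorname{zone}_s(p)$ form $\Omega(s,y)$. All other tiles have level at least $s$, so those touching $I$ form $O(1)$ runs in expectation.

It remains to check that $(s,y)$ is a $64$-border site. Since $j>f$, the minimality of $j$ gives

$$512\cdot2^s<|p-q|\le1024\cdot2^s.$$

Also $|y-p|<16\cdot2^s$. Hence $[y\pm66\cdot2^s]$ avoids $q$ and lies within $2^{s+11}$ of it. This interval is inside the occurrence of $w$, and thus inside $Y$ or $Z$. Finally, $\langle y,64\cdot2^s\rangle$ has no period at most $2^s/16$, because $(s,y)$ is singular. ∎

**Lemma 19.** *We have $\mathbb E|U|=O(gH)$ and $\mathbb E\,\delta(U)=O(g)$.*

*Proof.* Consider the core of $(t,x)\in F$, and let $b$ be the number of positions of $B_{t-1}$ in it. Then $\mathbb Eb=O(1)$. By Lemma 4(2), the core has at most $b+1$ chosen blocks.

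A leader that makes a $(t-1)$-block of this core active lies within $48\cdot2^{t-1}$ of $x$. At most one leader of level $t-1$ is this close. If it exists, call it the leader of the core. The descriptions from the core consist, in total, of $O(b+1)$ runs of inactive $(t-1)$-blocks and at most $b+1$ disjoint substrings of this leader's word $\Omega$. Lemmas 9 and 12(2) now give $\mathbb E|U|=O(gH)$.

Next, suppose that two leaders $(s,y)$ and $(s,y')$ belong to the same class of $64$-border sites. By Lemmas 7 and 12(3), some $(s,y'+d)$ with $|d|\le2^s$ is a leader with word $\Omega(s,y)$. Distinct leaders are farther apart than this, so $d=0$. Thus all leaders in one class have the same word.

List the following words:

1. the reference words, by increasing length of their symbols;
2. the word $\Omega$ of one fixed leader from each class of $64$-border sites that contains a leader, by increasing level;
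3. the words $\Omega$ of the leaders of the cores;
4. all descriptions.

By Lemmas 17 and 18 and the first part of this proof, each word can be assembled from earlier ones. By Lemmas 7 and 9, the total number $M$ of parts satisfies $\mathbb EM=O(g)$.

We now bound $d_k(U)$. There are at most $M$ descriptions. So at most $3kM$ substrings of length $k$ contain a separator, or the first or last letter of an encoded description.

Any other substring encodes $k$ consecutive maximal runs of a description, with a further tile on each side. Take the word consisting of these runs and the two tiles, and locate it in the earliest listed word that contains it. It is not a run and does not occur in an earlier word, so it crosses a boundary between parts. For each boundary there are at most $k+2$ possibilities for the $k$ runs.

Hence $d_k(U)\le3kM+(k+2)M\le6kM$, and $\delta(U)\le6M$. ∎

*Proof of Theorem 2.* Compute $F$, sample the blocks and $\theta$, and form $U$. Then apply Theorem 1 and Lemma 13. Only positions within distance $O(n)$ of $T$ are involved, so the expected running time is polynomial. With $\delta=\delta(U)$, the inequality $\log u\le u$ gives

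$$\delta\log\frac{2|U|}{\delta}\le\delta\log(2H)+\frac{|U|}{H}.$$

By Lemmas 13 and 19, the expected size of the output is $O(g\log(2H))=O(g\log\log(4n/g))$. ∎

## 4 Straight-Line Programs

The smallest SLP for $T$ has at least $g$ rules. The next theorem therefore gives the approximation ratios for SLPs stated in the abstract.

**Theorem 20.** *Let $T$ have length $n\ge4$, and let $E\ge2$ be such that $T$ has no nonempty substring $u^e$ with $e>E$. In expected polynomial time one can construct an SLP for $T$ of expected size*

$$O\bigl(g\,(\log E+\log\log n\cdot\log\min\{E,\log n\})\bigr).$$

*Proof.* Before applying Theorem 1, insert a new separator into $U$ after every $H$ letters. This at most doubles $|U|$ and increases $\delta(U)$ by at most $|U|/H$. So the bounds of Lemma 19 still hold, and Lemma 13 applies unchanged. A power contains no separator, so all exponents in $\Gamma$ are now at most $H$.

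The resulting grammar has $O(g\log\log n)$ rules in expectation. By the proof of Lemma 13, only an expected $O(g)$ of its power rules do not come from $\Gamma$.

Delete the symbols that are not used in deriving $T$. All remaining exponents are at most $E$. Replace each rule $X=Y^k$ by at most $2\log k$ concatenations, using repeated squaring. A rule from $\Gamma$ costs $O(\log\min\{E,H\})$, and any other power rule costs $O(\log E)$. Summing these costs proves the bound. ∎

We prove no matching lower bound. It remains open whether the smallest run-length grammar can be approximated within a constant factor in polynomial time.
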